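\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D_+}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\mathsf N}
\newcommand{\MM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{The scaling limit of critical FK-Ising clusters in dimension five}
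\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the clusters of the critical nearest-neighbour FK-Ising model on $\Z^5$ converge in law, together with their rescaled counting measures, and that the limit is invariant under all M\"obius transformations. The limit is identified through the continuum Gaussian free field (GFF). We give axioms for an excursion of the five-dimensional GFF, modelled on the planar first passage sets of Aru, Lupu and Sep\'ulveda: it is a positive measure outside of whose support the field is again a GFF. We show that these axioms determine the law of the excursion, and that every subsequential limit of the FK-Ising clusters satisfies them.
\end{abstract}

\maketitle

\section{Introduction}

The Fortuin--Kasteleyn (FK) representation describes the Ising model through a dependent percolation model whose clusters receive independent signs. At criticality, and in every dimension from two to five, these clusters are expected to have a conformally invariant scaling limit. In the plane this is a theorem \cite{Smi,KS}. To our knowledge, it has not been proved in any higher dimension.

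In dimension five the spins are asymptotically Gaussian \cite{Aiz}, but the clusters are not mean-field. Chayes, Coniglio, Machta and Shtengel \cite{CCMS} predicted that the upper critical dimension of the clusters is six. Simulations give them the fractal dimension $7/2$ in $\Z^5$ \cite{FZD}, and a field theory for them is proposed in \cite{WJ}. Van Engelenburg, Garban, Panis and Severo \cite{EGPS} confirmed the prediction of \cite{CCMS}. Their bounds place the five-dimensional one-arm probability at distance $N$ between $cN^{-3/2}$ and $CN^{-1}$.

The closest earlier result concerns another model, the sign clusters of the metric graph Gaussian free field (GFF) of Lupu \cite{Lup}. Werner \cite{Wer} conjectured that these have a scaling limit in dimensions three, four and five. Cai and Ding \cite{CD2} recently proved this, together with conformal invariance. Their proof works with the Poisson soup of loops that underlies the metric graph GFF. The Ising model has no such exact structure.

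In this article we prove existence and conformal invariance of the scaling limit for the FK-Ising clusters on $\Z^5$. The model is the nearest-neighbour one, and there is no small parameter.

Our starting point is the first passage set of the planar GFF, introduced by Aru, Lupu and Sep\'ulveda \cite{ALS}. They characterize this set by two properties: the field is a positive measure on it, and a GFF with constant boundary values outside of it. They obtain uniqueness from a one-sided comparison with a reference set, which becomes an equality because the expectations agree. They also relate the measure to the geometry of its support through exponentials of the field. We follow the same plan, but the comparison has to be different, since theirs uses level lines. We replace it by an inequality between Laplace functionals, which gives uniqueness in law.

Several other ideas are borrowed. Discrete interfaces were identified through local sets of the GFF in \cite{SS,DLQ}, and planar excursions of the GFF are studied in \cite{ALS2}. The functional of Section \ref{s:dual} is a rewriting of the two-set connection formula of Lupu and Werner \cite{LW}. Lemma \ref{l:vertex} is a version, for inhomogeneous couplings, of the way Panis \cite{Pan} sharpened the Aizenman--Graham inequality \cite{AG} by mixing. Screening by random obstacles is used for the metric graph GFF in \cite{CD1,DPR}.

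\subsection{Overview of results}

Consider the critical FK-Ising model on $\Z^5$. To each cluster $\CC$ attach the set $\CC/N$ and the measure
\[\nu_\CC=b_N\sum_{x\in\CC}\delta_{x/N},\]
where $b_N\asymp N^{-7/2}$ is the normalization \eqref{e:bN}. Our main result is Theorem \ref{t:main}. It says that
{\it\begin{itemize}
\item as $N\to\infty$, the collection of all pairs $(\CC/N,\nu_\CC)$ converges in law, for the Hausdorff distance on sets and the weak topology on measures;
\item each limiting set is the support of its measure, and finitely many of them cross any given annulus;
\item the law of the limiting sets is invariant under all M\"obius transformations, and the measures are covariant with exponent $7/2$.
\end{itemize}}
\noindent In particular, {\it the probability that two disjoint balls are connected converges to a conformal invariant of the pair of balls} (Corollary \ref{c:balls}).

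The limit has the following description. For an open set $V$ we define an excursion measure of $V$ (Definition \ref{d:exc}). It is the intensity that the clusters must have if they are to decompose the GFF in $V$. We prove in Theorem \ref{t:unique} that {\it $V$ has at most one excursion measure, and that if it exists, it is the limit of the intensities of the sign clusters of the metric graph GFF in $V$}. We then show that, given finitely many limiting FK-Ising clusters, {\it the intensity of the remaining ones is the excursion measure of the complement}. This determines the law.

\subsection{Outline of the paper}

Section \ref{s:prel} collects the results that we quote and a few of their consequences. Section \ref{s:exc} proves uniqueness of excursion measures and does not involve the Ising model. In Section \ref{s:green} we show that the Ising two-point function outside a sufficiently thick set converges to a Dirichlet Green's function. In Section \ref{s:thick} we show that all macroscopic clusters are sufficiently thick. Section \ref{s:limit} puts these together.

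\section{Preliminaries}\label{s:prel}

The dimension is five throughout. On the lattice, distances refer to the supremum norm, and $\Lambda_r(x)$ is the box of radius $r$ around $x$, with $\Lambda_r=\Lambda_r(0)$. Euclidean balls are written $B(x,r)$. For an edge $e=\{u,u+\mathbf e_i\}$ we put $\sigma_e=\sigma_u\sigma_{u+\mathbf e_i}$, and we identify $e$ with $u$ when it is the argument of a kernel. We write $\DD(V)$ for the non-negative smooth functions with compact support in $V$. Constants may depend on fixed test functions.

\subsection{The Ising model and its clusters}

For couplings $0\le J_e\le\beta_c$ on the edges of $\Z^5$, let $\langle\cdot\rangle_J$ and $\phi_J$ be the free infinite-volume Ising and FK-Ising measures, and let $G_J(x,y)=\langle\sigma_x\sigma_y\rangle_J$. We omit $J$ when $J\equiv\beta_c$. If $T$ is a set of edges, or of vertices, then $J\setminus T$ is obtained by setting $J$ to zero on the edges in $T$, or incident to $T$. Combinatorial identities are derived in finite volume and passed to the limit. We use the following facts.

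\begin{enumerate}[({I}1)]
\item The spins are obtained by giving independent fair signs to the clusters. The measure $\phi_J$ is stochastically increasing in $J$. Given the union $T$ of the clusters of a finite set of vertices, the rest has law $\phi_{J\setminus T}$ \cite{Gri}. All clusters are finite \cite{AF}.
\item $G(0,x)\asymp(1+|x|)^{-3}$, by the infrared bound \cite{FSS} and by \cite{DP}. With the gradient estimate \cite[Proposition 5.9]{ADC}, this gives $|G(0,x)-G(0,x+\mathbf e_i)|\le C(1+|x|)^{-4}$.
\item The Gaussian inequality \cite{New1}: $\langle\sigma_x\prod_i\sigma_{x_i}\rangle_J\le\sum_jG_J(x,x_j)\langle\prod_{i\ne j}\sigma_{x_i}\rangle_J$.
\item The Simon--Lieb inequality \cite{Sim,Lie}: for $J'\le J$,
\[G_J(x,y)\le G_{J'}(x,y)+\sum_{(u,v):\,u\sim v}G_{J'}(x,u)(J-J')_{uv}G_J(v,y).\]
This form is obtained by splitting each edge into parallel edges with couplings $J'$ and $J-J'$.
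\item There is $C_1$ such that, with $\beta_\ell=(\beta_c-C_1\ell^{-2})_+$, for every $\ell\ge1$ there is a set $0\in S\subset\Lambda_{\ell-1}$ with
$\beta_\ell\sum_{u\in S,\,v\notin S,\,v\sim u}\langle\sigma_0\sigma_u\rangle_{S,\beta_\ell}\le1/2$. This is the bound $C(\beta_c-\beta)^{-1/2}$ on the sharp length proved in \cite{DP}.
\item For $h\ge0$ of finite support and $X=\sum_xh_x\sigma_x$,
\[0\le\tfrac12\langle X^2\rangle_J-\log\langle e^X\rangle_J\le\tfrac1{12}\sum_x(Gh(x))^4,\]
by the Lee--Yang product formula \cite{New2} and the tree diagram bound \cite{Aiz}.
\end{enumerate}

From (I2) we get
\begin{equation}\label{e:3G}
G(x,w)G(w,y)\le CG(x,y)\big(G(x,w)+G(w,y)\big),\qquad\sum_wG(x,w)G(w,y)\le\frac C{1+|x-y|}.
\end{equation}
Griffiths' inequality and two applications of (I3) give, for $\sigma_S=\prod_{x\in S}\sigma_x$,
\begin{equation}\label{e:der}
0\le\partial_{J_e}\langle\sigma_S\rangle_J=\langle\sigma_S;\sigma_e\rangle_J\le C\sum_{x,y\in S,\ x\neq y}G(x,e)G(e,y).
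\end{equation}

Let $g$ be the Green's function of $-\Delta$ on $\R^5$. We set
\begin{equation}\label{e:bN}
A_N=N^3G(0,N\mathbf e_1)/g(0,\mathbf e_1)\asymp1,\qquad b_N=A_N^{-1/2}N^{-7/2},
\end{equation}
and $G_J[f,f]=b_N^2\sum_{x,y}G_J(x,y)f(x/N)f(y/N)$.

The next lemma applies to the measures $\nu_\CC$ under any $\phi_J$, by (I2) and (I3). It also applies to the sign clusters of Section \ref{s:exc}.

\begin{lemma}\label{l:mom}
Let $(\mu_k)$ be random measures on $N^{-1}\Z^5$. Suppose that, with independent fair signs, $\|\sum_k\pm\mu_k(B(x,r))\|_p\le C\sqrt p\,r^{7/2}$ for all $x$, $p\ge2$ and $r\ge1/N$. Then the same bound holds for $\Sigma(B(x,r))$, where $\Sigma(B)^2=\sum_k\mu_k(B)^2$. Moreover, for each $R$ there is a random $F$, with all moments bounded uniformly in $N$, such that
\begin{equation}\label{e:upper}
\mu_k(B(x,r))\le Fr^{7/2}\sqrt{\log(e/r)}\qquad\text{for all }k,\ |x|\le R,\ 1/N\le r\le1.
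\end{equation}
\end{lemma}

\begin{proof}
The first claim is Jensen's inequality, because $\Sigma(B)^2$ is the conditional second moment of the signed sum. So $r^{-7/2}\Sigma(B(x,r))$ has Gaussian tails. The second claim follows from a union bound over $O(r^{-5})$ balls for each dyadic $r$.
\end{proof}

\subsection{Random currents}

We refer to \cite{Aiz,ADC} for this subsection. Let $\PP_J^{xy}$ be the law of a current with sources $x,y$, and let $\PP_J^{xy,zt}$ be the law of two independent currents. Connections refer to their sum. By the switching lemma, for any event $\mathcal A$ depending on the sum,
\begin{equation}\label{e:switch}
G_J(x,u)\,\PP_J^{xu,\emptyset}(w\lr u,\ \mathcal A)=G_J(x,w)G_J(w,u)\,\PP_J^{xw,wu}(\mathcal A).
\end{equation}

Let $y\notin\Lambda_n(u)$. Follow the odd edges of a current from the source $y$, inspecting the edges at each vertex in a fixed order, until $\Lambda_n(u)$ is reached. This gives the stopped backbone $\gamma$, its endpoint $z_\gamma$, and the set $\bar\gamma=\{e_1,e_2,\dots\}$ of inspected edges. For every odd function $O$ of the spins in $\Lambda_n(u)$,
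\begin{gather}
\langle\sigma_yO\rangle_J=\sum_\gamma\rho_J(\gamma)\langle\sigma_{z_\gamma}O\rangle_{J\setminus\bar\gamma},\label{e:back}\\
\rho_J(\gamma)=\prod_{e\in\gamma}\tanh J_e\ \prod_i\big(1+\tanh J_{e_i}\langle\sigma_{e_i}\rangle_{J\setminus\{e_1,\dots,e_i\}}\big)^{-1}.\label{e:rho}
\end{gather}

Finally, we use the mixing property of critical currents \cite[Theorem 6.4]{ADC}; see also \cite{Pan}, which covers all $d\ge3$.
\begin{enumerate}
\item[(I7)] For all $\ell$ and $\eps>0$, the following holds for $n$ large enough. If $y,y'\notin\Lambda_n$, the event $\mathcal A$ depends on the edges in $\Lambda_\ell$, and $\mathcal B$ depends on the edges outside $\Lambda_n$, then
\[|\PP^{0y}(\mathcal A\cap\mathcal B)-\PP^{0y}(\mathcal A)\PP^{0y}(\mathcal B)|\le\eps,\qquad|\PP^{0y}(\mathcal A)-\PP^{0y'}(\mathcal A)|\le\eps.\]
\end{enumerate}

\subsection{Two consequences of the Simon--Lieb inequality}

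\begin{lemma}\label{l:SL}
Let $w=G_J(\cdot,y)$ with $y\notin\Lambda_\ell(x)$.
\begin{enumerate}[(i)]
\item If $J\le\beta_\ell$ on the edges of $\Lambda_\ell(x)$, then $w(x)\le\frac12\max_{\Lambda_\ell(x)}w$.
\item For large $\ell$ and any $J$, we have $w(x)\le\big(\frac23+C\ell^{-2}\sum_{u\in\Lambda_\ell(x)}G_J(x,u)\big)\max_{\Lambda_\ell(x)}w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $S$ from (I5). Apply (I4) with $J'=J\wedge\beta_\ell$ inside $x+S$ and $J'=0$ elsewhere. For (ii), use that $\beta_c/\beta_\ell\le4/3$ when $\ell$ is large.
\end{proof}

\begin{lemma}\label{l:box}
For $s\ge2$ and $x,y\notin\Lambda_{3s}(z)$,
\[G_J(x,y)-G_{J\setminus\Lambda_s(z)}(x,y)\le Cs^3\max_{\Lambda_{3s}(z)}G_J(x,\cdot)\,\max_{\Lambda_{3s}(z)}G_J(\cdot,y).\]
\end{lemma}

\begin{proof}
Let $d(u)$ be the distance from $u$ to $\Lambda_s(z)$, and $d_e=\min_{u\in e}d(u)$. Fix $\lambda\ge\max(144C_1,4\beta_c)$. Put $J'_e=(J_e-\lambda d_e^{-2})_+$ if $d_e\le s$, and $J'_e=J_e$ otherwise. Then $J'\le J\setminus\Lambda_s(z)$.

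Let $m(t)=\max_{d(u)\le t}G_{J'}(x,u)$, so that $m(2)=0$. For $3\le t\le s/2$, three applications of Lemma \ref{l:SL}(i) with $\ell=\lfloor t/3\rfloor$ give $m(t)\le m(2t)/8$. Hence $m(t)\le C(t/s)^2m(s+1)$ for $t\le s+1$. It follows that $G_{J'}(x,u)(J-J')_{uv}\le Cs^{-2}m(s+1)$ on each of the $O(s^5)$ edges where $J'\ne J$. We conclude by (I4).
\end{proof}

\subsection{Regular measures}

For an open set $V\subset\R^5$, let $g_V$ be its Dirichlet Green's function, extended by zero. Let $H_0^1(V)$ be the completion of the test functions for the energy $\EE(h)=\int|\nabla h|^2$. Sobolev functions are always taken quasi-continuous, and ``quasi-everywhere'' means outside a polar set; see \cite{AH}. For a measure $\alpha$ that charges no polar set, the Green's function $g_{V,\alpha}$ of $-\Delta+\alpha$ satisfies
\begin{equation}\label{e:var}
g_{V,\alpha}(f,f)=\max_{h\in H^1_0(V)}\Big(2\int fh-\EE(h)-\int h^2d\alpha\Big).
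\end{equation}
We write $g_\alpha$ when $V=\R^5$.

\begin{defn}[Regular measures]
A non-zero measure $\nu$ with compact support is regular if $\nu(B(x,r))\le Fr^{13/4}$ for some $F$ and all $x,r$, and if every $h\in H^1_{loc}(\R^5)$ that vanishes $\nu$-a.e.\ vanishes quasi-everywhere on $\supp\nu$.
\end{defn}

Regularity is preserved by finite sums, by diffeomorphisms, and by multiplication by smooth positive functions. If $\nu$ is regular and $\chi_j\uparrow\infty$ on $V$, then taking a weak limit of the maximizers in \eqref{e:var} gives
\begin{equation}\label{e:hard}
g_{V,\chi_j\nu}(f,f)\downarrow g_{V\setminus\supp\nu}(f,f).
\end{equation}

Let $\rho_\eta$ be a smooth radial mollifier at scale $\eta$. If $m$ has total mass $|m|$ and $m(B(x,r))\le Fr^{13/4}$, then
\begin{equation}\label{e:moll}
\Big|\int h\,d(m-m*\rho_\eta)\Big|^2\le CF|m|\,\eta^{1/4}\,\EE(h).
\end{equation}
Indeed, the Green energy of $m-m*\rho_\eta$ is at most $C\iint|x-y|^{-3}\min(1,\eta/|x-y|)\,dm\,dm$. The same bound holds on a lattice of mesh less than $\eta$, with the discrete energy.

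\begin{lemma}\label{l:crit}
Let $\nu$ be carried by a non-empty compact set $K$, with $\nu(B(x,r))\le Fr^{7/2}\sqrt{\log(e/r)}$ for $r\le1$. Suppose that there are $c,r_0>0$ such that, for each $z\in K$, the set
\[I_z=\{i\ge1:\nu(B(z,r_04^{-i}))\ge c\,4^{-7i/2}\}\]
has positive lower density. Then $\nu$ is regular and $\supp\nu=K$.
\end{lemma}

\begin{proof}
Only the condition on $h$ needs a proof. Let $B_i=B(z,r_04^{-i})$, and let $h_i$ be the Lebesgue average of $h$ over $B_i$. For quasi-every $z$, we have $h_i\to h(z)$ and $\sum_i4^{3i}\int_{2B_i}|\nabla h|^2<\infty$. The second statement holds because the Newtonian potential of a finite measure is finite quasi-everywhere.

For such a $z\in K$ and for $i\in I_z$, the normalized restriction $m_i$ of $\nu$ to $B_i$ has Green energy at most $C\sqrt i\,4^{3i}$. Since $h=0$ $\nu$-a.e., a cut-off and the Poincar\'e inequality give
\[h_i^2=\Big|\int(h-h_i)\,dm_i\Big|^2\le C\sqrt i\,4^{3i}\int_{2B_i}|\nabla h|^2.\]
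So $\sum_{i\in I_z}i^{-1/2}h_i^2<\infty$. As $\sum_{i\in I_z}i^{-1/2}=\infty$, we get $h(z)=0$.
\end{proof}

\section{Excursion measures of the continuum GFF}\label{s:exc}

Let $V\subset\R^5$ be open, and let $\Phi$ be a zero boundary GFF in $V$. A first passage set, in the sense of \cite{ALS}, writes the GFF with a positive shift $u$ as a positive measure $\nu$ plus a GFF in the complement of the set. Suppose that the set is $\supp\nu$, and put
\[q_\nu(f)=g_V(f,f)-g_{V\setminus\supp\nu}(f,f).\]
In terms of Laplace transforms, the decomposition reads $\E[e^{-\nu(f)-q_\nu(f)/2}]=e^{-\int uf}$. Condition (3) below is this identity for an infinitesimal shift in the direction $g_Vf_0$.

\begin{defn}[Excursion measures]\label{d:exc}
A $\sigma$-finite measure $\NN$ on finite measures is an excursion measure of $V$ if:
\begin{enumerate}
\item $\NN$-a.e.\ $\nu$ is regular and satisfies $\nu(\R^5\setminus V)=0$;
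\item for $f_0\in\DD(V)$ and $s\le1$, we have $\NN[\nu(f_0);\diam\supp\nu>s]\le C(f_0)s^{-3/2}$;
\item for $f_0,f\in\DD(V)$ with disjoint supports,
\[\NN\big[\nu(f_0)\big(1-e^{-\nu(f)-q_\nu(f)/2}\big)\big]=g_V(f_0,f).\]
\end{enumerate}
\end{defn}

The reference objects are the following. For each open set $O$, fix finite sets $O_n\subset O\cap n^{-1}\Z^5$ that exhaust $O$ slowly enough for the discrete Dirichlet Green's functions $G_O^n$ to converge weakly to $g_O$. Let $\varphi_n^O$ be the zero boundary GFF on the metric graph formed by the edges incident to $O_n$. It is normalized so that $\varphi_n^O(f)=n^{-5}\sum_x\varphi_n^O(x)f(x)$ has variance $G_O^n(f,f)$.

To a connected set on which a field $\varphi$ does not vanish we attach the measure $n^{-5}\sum|\varphi(x)|\delta_x$, the sum being over its vertices. Let $(\mu_k)$ be the measures of the sign clusters of $\varphi_n^V$, and put
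\[L_n(f_0,f)=\E\sum_k\mu_k(f_0)\big(1-e^{-\mu_k(f)}\big),\qquad L(f_0,f)=\NN\big[\nu(f_0)\big(1-e^{-\nu(f)}\big)\big].\]

\begin{thm}\label{t:unique}
If $\NN$ is an excursion measure of $V$, then $L_n(f_0,f)\to L(f_0,f)$ for all $f_0,f\in\DD(V)$. In particular, $V$ has at most one excursion measure.
\end{thm}

The second statement follows from the first. Indeed, $f\mapsto L(f_0,f+f_0)-L(f_0,f)$ is the Laplace functional of the finite measure $\nu(f_0)(1-e^{-\nu(f_0)})\NN(d\nu)$.

We use three facts from \cite{Lup}. The field $\varphi_n^O$ has the strong Markov property. Given its absolute value, the signs of its clusters are independent and fair. Lastly, its square is the occupation field of a loop soup with the same clusters. Keeping only the loops inside a smaller graph, the last fact gives, for $U_n\subset O_n$,
\begin{equation}\label{e:loop}
\E\big[|\varphi_n^O(x)\varphi_n^O(y)|;\ x\lr y\text{ in }\{\varphi_n^O\ne0\}\text{ within the metric graph of }U_n\big]\ge G^n_U(x,y).
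\end{equation}

We also record two consequences of (3), valid for all $f_0,f\in\DD(V)$:
\begin{equation}\label{e:two}
\NN[\nu(f_0)\nu(f)]=g_V(f_0,f),\qquad\NN\big[\nu(f_0)\big(1-e^{-\nu(f)-q_\nu(f)/2}\big)\big]\ge g_V(f_0,f).
\end{equation}
For disjoint supports, (3) gives $\NN[\nu(f_0)q_\nu(f)]<\infty$, since $q_\nu(f)$ is bounded. Replacing $f$ by $tf$ and letting $t\to0$ then gives the first identity. It extends to all pairs because $\nu$ has no atoms. For the inequality, split $f_0$ by a fine partition of unity, cut $f$ off near each piece, and use monotonicity in $f$.

\subsection{A dual functional}\label{s:dual}

Fix $f\in\DD(V)$ and let $\psi(s)=s-\log(2-e^{-s})$. For an open set $U$ and a field $\varphi$, put
\[Y_U(\varphi)=\exp\Big(-\sum_j\psi(\mu_j(f))\Big),\]
where $\mu_j$ are the measures of the components of $\{\varphi<0\}$ within the metric graph of $U_n$. This depends only on the field near $U$.

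\begin{lemma}\label{l:Y}
Let $U\Subset O\subset V$ and $\varphi=\varphi_n^O$. For large $n$,
\[\E[e^{-\varphi(f)}Y_O]=1,\qquad Y_O\le Y_U\le1,\qquad\E[Y_U-Y_O]\le G_O^n(f,f)-G_U^n(f,f).\]
If $O=V$, then $\E[\varphi(f_0)e^{-\varphi(f)}Y_V]=-L_n(f_0,f)$.
\end{lemma}

\begin{proof}
Let $\mu_k$ and $\varsigma_k$ be the measures and signs of the clusters of $\varphi$. Then
\[e^{-\varphi(f)}Y_O=\prod_k\Big(1-\varsigma_k\big(1-e^{-\mu_k(f)}\big)\Big),\]
and averaging over the signs gives the two identities.

Next, $\psi(0)=\psi'(0)=0$ and $0\le\psi''\le2$. So $\psi(s)$ and $s^2-\psi(s)$ are both increasing and superadditive. Let $\mu_j'$ be the measures of the components of $\{\varphi\ne0\}$ within the metric graph of $U_n$. Then
\[0\le Y_U-Y_O\le\sum_k\mu_k(f)^2-\sum_j\mu'_j(f)^2,\]
and we conclude by \eqref{e:loop}.
\end{proof}

Consider the countably many pairs $U\Subset W\Subset V$ of finite unions of rational balls. From any subsequence we can extract one along which $(\varphi_n^V,Y_V(\varphi_n^V))$ and all the pairs $(\varphi_n^W,Y_U(\varphi_n^W))$ converge in law. We work along it until the end of Section \ref{s:comp}.

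\begin{lemma}\label{l:local}
For each such pair there is a Borel function $y_{U,W}$ from distributions to $[0,1]$, depending only on the restriction to $W$, with the following property. Let $W\Subset O\subset V$, let $\Phi^O$ be a GFF in $O$, and let $\Psi$ be a bounded continuous function of finitely many averages of the field. Then
\[\E[\Psi(\varphi_n^O)Y_U(\varphi_n^O)]\to\E[\Psi(\Phi^O)y_{U,W}(\Phi^O)].\]
\end{lemma}

\begin{proof}
Let $(\Phi^W,Y)$ be the limit of $(\varphi_n^W,Y_U(\varphi_n^W))$, and write $\E[Y|\Phi^W]=H(\Phi^W)$. Decompose $\varphi_n^O=\varphi_n^W+h_n$ and $\Phi^O=\Phi^W+h$ by the Markov property. The function $h_n$ is discrete harmonic in $W_n$ and has locally bounded variance. So it converges to $h$ in law, locally uniformly in $W$ together with its discrete derivatives.

Take $\chi\in\DD(W)$ equal to $1$ near $\overline U$, and interpolate $\chi h_n$ linearly on edges. Then $Y_U(\varphi_n^O)=Y_U(\varphi_n^W+\chi h_n)$. Conditionally on $h_n$, the Cameron--Martin formula gives
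\begin{align*}
\E[\Psi(\varphi_n^O)Y_U(\varphi_n^O)]&=\E\big[\Psi\big(\varphi_n^W+(1-\chi)h_n\big)\,Y_U(\varphi_n^W)\,R_n\big],\\
R_n&=\exp\big(\varphi_n^W(-\Delta_n(\chi h_n))-\tfrac12\EE_n(\chi h_n)\big),
\end{align*}
with the discrete Laplacian and energy. The variables $R_n$ converge in law, jointly with the others, to their continuum analogue. All of them and their limit have mean one, so they are uniformly integrable. Passing to the limit and undoing the shift, we get $\E[\Psi(\Phi^O)H(\Phi^W+\chi h)]$.

Finally, $\Phi^W+\chi h=\chi\Phi^O+(1-\chi)\Phi^W$, and $\Phi^W=\sum_j\Phi^O(-\Delta v_j)v_j$ for an orthonormal basis $(v_j)$ of $H_0^1(W)$ made of test functions. So $H(\Phi^W+\chi h)$ is a function of $\Phi^O|_W$, and this function does not depend on $O$.
\end{proof}

For $O\subset V$ open, define $y_O=\inf_{U\Subset W\Subset O}y_{U,W}$. This function is decreasing in $O$ and depends only on the field in $O$. Let $y(\Phi)$ be the conditional expectation of the limit of $Y_V(\varphi_n^V)$ given the limiting field $\Phi$. Put
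\[\Theta=e^{-\Phi(f)}y(\Phi),\qquad\Theta_{x,r}=e^{-\Phi(f)}y_{V\setminus\overline B(x,r)}(\Phi).\]
By Lemmas \ref{l:Y} and \ref{l:local},
\begin{equation}\label{e:theta}
\Theta_{x,r}\ge\Theta\ \text{a.s.},\qquad\E[\Theta]=1,\qquad\E[\Phi(f_0)\Theta]=-\lim L_n(f_0,f).
\end{equation}
Removing a ball of radius $r$ from any domain $O$ lowers $g_O(f,f)$ by at most $\|gf\|_\infty^2$ times the capacity of the ball, that is, by at most $Cr^3$. We apply the two lemmas with $U\uparrow O\setminus\overline B(x,r)$. H\"older's inequality absorbs the Gaussian factors at the cost of a power $9/10$. We obtain, for every open $O\subset V$ and every test function $f'$,
\begin{gather}
\E\big[e^{-\Phi^O(f)}y_{O\setminus\overline B(x,r)}(\Phi^O)\big]\le1+Cr^{2.7},\label{e:K1}\\
\|\Theta_{x,r}-\Theta\|_2\le Cr^{1.35},\qquad\big|\E[\Phi(f')(\Theta_{x,r}-\Theta)]\big|\le C\|\Phi(f')\|_2\,r^{2.7}.\label{e:K2}
\end{gather}
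The constants depend only on $f$.

\subsection{Comparison with the metric graph}\label{s:comp}

Let $P$ be the law of $\Phi$, and let $P_\nu$ be the law of $\nu$ plus a GFF in $V\setminus\supp\nu$. We use the same letters for the expectations.

\begin{lemma}\label{l:L2}
Let $\overline B(x,r)\subset V$ and $\supp\nu\subset B(z,s)$, with $z\in B(x,r/4)$ and $s/r$ small enough. For the field restricted to $V\setminus\overline B(x,r)$,
\[\|dP_\nu/dP-1\|_{L^2(P)}\le C(s/r)^3.\]
\end{lemma}

\begin{proof}
Both restrictions are centred Gaussian, and their covariances differ by the non-negative form $q_\nu$. Let $f'$ be supported outside $\overline B(x,r)$, so that $h=g_Vf'$ is harmonic in $B(x,r)$. The number $q_\nu(f')$ is the least energy of a function in $H_0^1(V)$ that equals $h$ on $\supp\nu$. A cut-off gives $q_\nu(f')\le Cs^{-2}\int_{B(z,2s)}h^2$.

For an $\EE$-orthonormal family $(h_j)$ of such functions, the mean value property and Bessel's inequality give $\sum_jh_j^2\le Cr^{-3}$ on $B(z,2s)$. So the eigenvalues $\lambda_j$ of $q_\nu$ relative to $g_V$ have sum at most $C(s/r)^3$. Now $\|dP_\nu/dP\|_2^2=\prod_j(1-\lambda_j^2)^{-1/2}$.
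\end{proof}

\begin{prop}\label{p:comp}
For all $f_0,f\in\DD(V)$, we have $\liminf L_n(f_0,f)\ge L(f_0,f)$.
\end{prop}

\begin{proof}
Write $f_0=\sum_if_i$ with $O(\eps^{-5})$ uniformly bounded functions $f_i\in\DD(B(x_i,\eps))$, where $x_i\in\supp f_0$. Cutting $f$ off near each $f_i$ decreases $\sum_iL_n(f_i,f)$. By \eqref{e:two}, it changes $\sum_iL(f_i,f)$ by $O(\eps^2)$. So we may assume that $f_0$ and $f$ have disjoint supports. We take the subsequence of Section \ref{s:dual} so that it realizes the lower limit.

For $f'\in\DD(V\setminus\overline B(x_i,4\eps))$, condition (3) says that
\[\NN\big[\nu(f_i)(P_\nu-P)[e^{-\Phi(f')}]\big]=P[\Phi(f_i)e^{-\Phi(f')}].\]
By (2) and Lemma \ref{l:L2}, the expression $\NN[\nu(f_i)(P_\nu-P)]$ defines a finite signed measure for the field outside $\overline B(x_i,4\eps)$, and these exponentials are integrable for it. Laplace transforms on an open orthant determine a signed measure. So this measure equals $\Phi(f_i)P$. Applying it to $\Theta_i=\Theta_{x_i,4\eps}$ and summing, we get
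\begin{equation}\label{e:key}
\sum_iP[\Phi(f_i)\Theta_i]=\sum_i\NN\big[\nu(f_i)\big(P_\nu[\Theta_i]-P[\Theta_i]\big)\big].
\end{equation}
Since $\|\Phi(f_i)\|_2\le C\eps^{7/2}$, \eqref{e:theta} and \eqref{e:K2} show that the left side is $-\lim L_n(f_0,f)+O(\eps^{1.2})$. We split the right side according to $s=\diam\supp\nu$.

\emph{The case $s>\eps^{3/2}$.} Let $O=V\setminus\supp\nu$. We have $y_{V\setminus\overline B(x_i,4\eps)}\le y_{O\setminus\overline B(x_i,4\eps)}$ everywhere, and the latter function is unchanged by adding $\nu$ to the field. So \eqref{e:K1} gives
\[P_\nu[\Theta_i]\le e^{-\nu(f)}(1+C\eps^{2.7}).\]
Also $P[\Theta_i]\ge1$. By (2), these $\nu$ contribute at most
\[-\NN\big[\nu(f_0)(1-e^{-\nu(f)});\ s>\eps^{3/2}\big]+C\eps^{2.7-2.25}.\]

\emph{The case $s\le\eps^{3/2}$.} Write $\Theta_i$ as a telescoping sum of the terms $\Theta_{x_i,r}-\Theta_{x_i,2r}$, for $r=4\eps,8\eps,\dots$, plus a last term $\Theta_{x_i,r}$ with $r$ of order one. Lemma \ref{l:L2} and \eqref{e:K2} give
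\[|P_\nu[\Theta_i]-P[\Theta_i]|\le C\sum_r(s/r)^3r^{1.35}\le Cs^3\eps^{-1.65}.\]
By (2), $\NN[\nu(f_0)s^3;\ s\le\eps^{3/2}]\le C\eps^{2.25}$. So these $\nu$ contribute $O(\eps^{0.6})$.

Letting $\eps\to0$ in \eqref{e:key} proves the proposition.
\end{proof}

\subsection{From the comparison to an equality}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Fix $f_0,f,\chi\in\DD(V)$, a number $\lambda>0$, and a small $\eta$. Let $\Pi$ be a Poisson process of Brownian paths in $V$, with generator $\Delta$, in which the paths from $x$ to $y$ have total intensity $\frac12f(x)g_V(x,y)f(y)\,dx\,dy$. Let $\ell$ be its occupation measure, and put $\xi=\lambda\chi\,(\rho_\eta*\ell)\in\DD(V)$. The process $\Pi$ is empty with probability $p=e^{-g_V(f,f)/2}>0$. Define $\Pi_n$, $\xi_n$, $p_n$ in the same way from the random walk in $V_n$. By Donsker's theorem, $p_n\to p$ and $\xi_n\to\xi$ in law for the supremum norm.

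By the Feynman--Kac formula, with $\alpha=\lambda(\chi\nu)*\rho_\eta$,
\begin{equation}\label{e:FK}
\E[e^{-\nu(\xi)}]=\exp\big(-\tfrac12(g_V-g_{V,\alpha})(f,f)\big),
\end{equation}
and likewise on the lattice. We use this to show that the comparison of Proposition \ref{p:comp} is an equality on average.

\emph{The continuum side.} The maximizer $h$ in \eqref{e:var} satisfies $0\le h\le C$ and $\EE(h^2)\le C$. So \eqref{e:moll} gives $\limsup_{\eta\to0}g_{V,\alpha}(f,f)\le g_{V,\lambda\chi\nu}(f,f)$. By \eqref{e:hard}, \eqref{e:FK}, \eqref{e:two} and Fatou's lemma,
\begin{equation}\label{e:cont}
\liminf_{\lambda\chi\uparrow\infty}\ \liminf_{\eta\to0}\ \E[L(f_0,f+\xi)]\ge g_V(f_0,f).
\end{equation}

\emph{The discrete side.} Write $\varphi=\varphi_n^V$ and $u=G_V^nf$. Let $h_k$ be the potential of $f$ in the metric graph from which the $k$-th cluster has been removed, and let $q_k$ be the resulting decrease of $G^n_V(f,f)$. Conditioning on the cluster of a vertex $x$, and then shifting the field, we get
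\begin{align}
\E\sum_k\mu_k(f_0)\big(1-e^{-\mu_k(f)-q_k/2}\big)
&=2n^{-5}\sum_xf_0(x)\,\E\Big[\varphi(x)_+\Big(1-\frac{e^{-\varphi(f)}}{\E e^{-\varphi(f)}}\Big)\Big]\notag\\
&=2n^{-5}\sum_xf_0(x)\,\E\big[\varphi(x)_+-(\varphi(x)-u(x))_+\big]\le G_V^n(f_0,f).\label{e:disc}
\end{align}
As $q_k$ is bounded, it follows that $\E\sum_k\mu_k(f_0)q_k\le C$.

Let $m_k=\chi\mu_k$ and $\alpha_k=\lambda m_k*\rho_\eta$. Restricting a function on the metric graph to the vertices lowers its energy. Using $h_k$ in the discrete form of \eqref{e:var} therefore gives
\[(G_V^n-G^n_{V,\alpha_k})(f,f)\le q_k+\int h_k^2\,d\alpha_k.\]
We have $0\le h_k\le C$, and $h_k$ vanishes on the support of $m_k$. Moreover, $u$ is uniformly Lipschitz near $\supp\chi$, and $u-h_k$ has energy at most $q_k$. By \eqref{e:upper} and \eqref{e:moll},
\[\int h_k^2\,d\alpha_k\le C\lambda\int h_k\,d(m_k*\rho_\eta-m_k)\le C\lambda\Big(\eta\,\mu_k(\chi)+\eta^{1/8}\sqrt{Fq_k\,\mu_k(\chi)}\Big).\]
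Multiply by $\mu_k(f_0)$, sum over $k$ and take expectations. By Lemma \ref{l:mom}, $\E[F\sum_k\mu_k(f_0)\mu_k(\chi)]\le C$. So the Cauchy--Schwarz inequality, \eqref{e:FK} and \eqref{e:disc} give
\begin{equation}\label{e:disc2}
\E[L_n(f_0,f+\xi_n)]\le G_V^n(f_0,f)+C(\lambda,\chi)\,\eta^{1/8}.
\end{equation}

\emph{Conclusion.} We have $|L_n(f_0,f')-L_n(f_0,f'')|\le G^n_V(f_0,|f'-f''|)$. So we may apply Proposition \ref{p:comp} and Fatou's lemma on the event that $\Pi_n$ is not empty. This gives
\[p\,\big(\limsup_nL_n(f_0,f)-L(f_0,f)\big)\le\limsup_n\E[L_n(f_0,f+\xi_n)]-\E[L(f_0,f+\xi)].\]
By \eqref{e:cont} and \eqref{e:disc2}, the right side can be made smaller than any positive number. Hence $\limsup L_n(f_0,f)\le L(f_0,f)$.
\end{proof}

\section{The two-point function in the presence of obstacles}\label{s:green}

We return to the Ising model. We first treat weak obstacles. Fix $M\geq1$. A \emph{dilution at scale $N$} is a function $a$ from the edges to $[0,\beta_c]$, supported in $\Lambda_{MN}$, such that
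\[\sum_{e\in\Lambda_t(x)}a_e\le Mt^{13/4}N^{-1/4}\qquad\text{for all $x$ and }t\ge1.\]
A subscript $a$ will stand for the couplings $\beta_c-a$. Error terms $o(\cdot)$ refer to $N\to\infty$, and they are uniform in $a$ and in the points involved.

We have $\|a\|_\infty\le MN^{-1/4}$. Write $(GaG)(x,y)=\sum_eG(x,e)a_eG(e,y)$. A dyadic decomposition and \eqref{e:3G} give, for all $x,y,t$,
\begin{equation}\label{e:kato}
\sum_{e\in\Lambda_t(x)}a_eG(e,y)\le C(t/N)^{1/4},\qquad GaG\le CG.
\end{equation}
By \eqref{e:3G} and \eqref{e:der}, for every local observable $O$ and every set of edges $T$,
\begin{equation}\label{e:loc}
\big|\langle O\rangle_{(\beta_c-a)\setminus T}-\langle O\rangle_{\beta_c\setminus T}\big|\le C_O\|a\|_\infty.
\end{equation}

\subsection{Local observables}

\begin{lemma}\label{l:odd}
Let $O$ be an odd local observable, and let $O_u$ be its translate by $u$. There is a number $c(O)$ such that, for $|y-u|\ge\sqrt N$,
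\[\langle\sigma_yO_u\rangle_a=c(O)\,G_a(y,u)+o(G(y,u)).\]
\end{lemma}

\begin{proof}
The function $\sigma_uO_u$ is a linear combination of products $\prod\sigma_e$ over distinct edges near $u$. In the current expansion at $\beta_c$, inserting $\sigma_e$ multiplies the weight by $\tanh\beta_c$ or $\coth\beta_c$, according to the parity of the current on $e$. So there is a bounded local function $X$ of the current such that, for large $n$ and every backbone $\gamma$ stopped at $\Lambda_n(u)$,
\[\rho(\gamma)\langle\sigma_{z_\gamma}O_u\rangle_{\beta_c\setminus\bar\gamma}=G(y,u)\,\mathbf E^{yu}[X;\gamma].\]
By (I7), $\mathbf E^{yu}[X]$ has a limit $c(O)$ as $|y-u|\to\infty$. Put $O'=O_u-c(O)\sigma_u$ and $I_a(\gamma)=\langle\sigma_{z_\gamma}O'\rangle_{(\beta_c-a)\setminus\bar\gamma}$. Given $\eps>0$, we can choose $n$ by (I7) so that
\begin{equation}\label{e:mix}
\sum_\gamma\rho(\gamma)|I_0(\gamma)|\le\eps\,G(y,u).
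\end{equation}
By \eqref{e:loc}, $I_a-I_0=o(1)$. By \eqref{e:back}, $\sum_\gamma\rho(\gamma)\le\sum_{z\in\Lambda_n(u)}G(y,z)\le C_nG(y,u)$. So \eqref{e:mix} holds for $I_a$, with $\eps+o(1)$ in place of $\eps$.

It remains to change the weights. By \eqref{e:rho} and \eqref{e:der},
\[\rho_a(\gamma)\le\rho(\gamma)e^{W(\gamma)},\qquad W(\gamma)=C\sum_{x\in\gamma}\tilde a(x),\qquad\tilde a(x)=\sum_ea_eG(x,e)^2,\]
where the sum is over the distinct vertices of $\gamma$. As $G^2$ is summable, \eqref{e:kato} shows that $G\tilde a$ is bounded. By \eqref{e:switch} and \eqref{e:3G},
\[G_a(y,u)\,\mathbf E_a^{yu}[W]\le C\sum_xG(y,x)\tilde a(x)G(x,u)\le CG(y,u).\]
The parity argument above also gives $|I_a(\gamma)|\le CG_{(\beta_c-a)\setminus\bar\gamma}(z_\gamma,u)$, with $C$ independent of $n$. Splitting \eqref{e:back} according to whether $W>t$, we obtain
\[|\langle\sigma_yO'\rangle_a|\le\big(C/t+e^t(\eps+o(1))\big)G(y,u).\]
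Take $t$ large, and then $\eps$ small.
\end{proof}

\begin{lemma}\label{l:vertex}
There is a constant $\kappa\ge0$ such that, if $x,y,e$ are at mutual distances at least $\sqrt N$,
\[\langle\sigma_x\sigma_y;\sigma_e\rangle_a=\kappa\,G_a(x,e)G_a(e,y)+o\big(G(x,e)G(e,y)\big).\]
\end{lemma}

\begin{proof}
Let $e=\{u,v\}$ and $J=\beta_c-a$. By the switching lemma, the left side is the sum of
\[G_a(x,u)G_a(v,y)\,\PP_a^{xu,vy}(u\not\lr v)=G_a(x,u)\,\mathbf E_a^{xu,\emptyset}\big[G_{J\setminus\KK}(v,y)\big]\]
and of the same term with $x$ and $y$ exchanged. Here $\KK$ is the cluster of $u$, and the equality is obtained by conditioning on it.

Let $\KK_\ell$ be the cluster of $u$ formed with the edges of $\Lambda_\ell(u)$ only. By (I4), replacing $\KK$ by $\KK_\ell$ costs at most
\[C\sum_wG(u,w)G(w,y)\,G_a(x,u)\,\PP_a^{xu,\emptyset}(w\in\KK\setminus\KK_\ell).\]
By \eqref{e:switch}, the product of the last two factors equals
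\[G_a(x,w)G_a(w,u)\,\PP_a^{xw,wu}\big(w\not\lr u\text{ in }\Lambda_\ell(u)\big).\]
This is at most $G(x,w)G(w,u)$. So by \eqref{e:3G}, the points with $|w-u|>\ell^{1/3}$ contribute at most $C(\ell^{-1/3}+N^{-1/2})G(x,u)G(u,y)$. For the other points, the second current has to connect $u$ to the boundary of $\Lambda_\ell(u)$. By \eqref{e:switch} again, the product is then at most
\[G(x,w)\sum_{|p-u|=\ell}G(w,p)G(p,u)\le C\ell^{-2}G(x,w).\]
The total cost is therefore at most $(C\ell^{-1/3}+o(1))G(x,e)G(e,y)$.

Now fix $\ell$ and a possible value $T$ of $\KK_\ell$. The quantity $G_a(x,u)\PP_a^{xu,\emptyset}(\KK_\ell=T)$ is a finite sum of products $\langle\sigma_xO_u\rangle_a\langle O'_u\rangle_a$. Here $O$ is odd, $O'$ is even, and both are local and depend continuously on the couplings. Also $G_{J\setminus T}(v,y)=\langle\sigma_y\sigma_vD\rangle_a/\langle D\rangle_a$, where $D$ is the product of $e^{-J_{e'}\sigma_{e'}}$ over the edges $e'$ incident to $T$. By Lemma \ref{l:odd} and \eqref{e:loc}, there is $\kappa_\ell$ such that
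\[\big|\langle\sigma_x\sigma_y;\sigma_e\rangle_a-\kappa_\ell G_a(x,e)G_a(e,y)\big|\le(C\ell^{-1/3}+o(1))\,G(x,e)G(e,y).\]
The case $a=0$ shows that $\kappa_\ell$ converges to some $\kappa\ge0$. By symmetry, $\kappa$ does not depend on the direction of $e$.
\end{proof}

\subsection{A resolvent equation}

\begin{prop}\label{p:res}
Uniformly in both arguments, $G_a=G-\kappa\,GaG_a+o(G)$.
\end{prop}

\begin{proof}
Write $G_t=G_{ta}$ for $t\in[0,1]$. Then $\partial_tG_t(x,y)=-\sum_ea_e\langle\sigma_x\sigma_y;\sigma_e\rangle_{ta}$. Consider the terms to which Lemma \ref{l:vertex} does not apply. By \eqref{e:der}, each is at most $Ca_eG(x,e)G(e,y)$. By \eqref{e:3G} and \eqref{e:kato}, those with $e$ within distance $\sqrt N$ of $x$ or $y$ sum to at most $CN^{-1/8}G(x,y)$. If $|x-y|\le\sqrt N$, a dyadic decomposition gives the same bound for the remaining edges. So
\[\partial_tG_t=-\kappa\,G_taG_t+o(G).\]
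The kernel $R_t=G_t-G+\kappa t\,GaG_t$ then satisfies $R_0=0$ and $\partial_tR_t=-\kappa R_taG_t+o(G)$. Since $GaG\le CG$, Gronwall's lemma for $\sup|R_t|/G$ gives $R_1=o(G)$.
\end{proof}

\begin{prop}\label{p:soft}
We have $\kappa>0$. Suppose that, along a subsequence, $A_N\to A$ and $N^{-3}\sum_ea_e\delta_{e/N}\to\alpha$. Then for every continuous $f$ of compact support,
\[N^{-2}\sum_yG_a(\lfloor Nx\rfloor,y)f(y/N)\to A\,g_{\kappa A\alpha}f(x),\]
locally uniformly in $x$. In particular, $G_a[f,f]\to g_{\kappa A\alpha}(f,f)$.
\end{prop}

\begin{proof}
By (I2), along a further subsequence $N^3G(0,\lfloor Nx\rfloor)$ converges, locally uniformly off the origin, to a function $g^*(x)\asymp|x|^{-3}$. We first identify $g^*$.

Apply Proposition \ref{p:res} to the dilution equal to $\lambda N^{-2}$ on the edges of $\Lambda_{MN}$. Iterating Lemma \ref{l:SL}(i) from the origin gives, for $v\in\Lambda_{MN}$,
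\[G_a(v,0)\le C(1+|v|)^{-3}e^{-c\sqrt\lambda|v|/N},\]
with absolute constants. Take weak limits of $N^3G_a(\lfloor N\cdot\rfloor,0)$ as $N\to\infty$, and then as $M\to\infty$. We obtain a function $\gamma_\lambda$, with the symmetries of the lattice, such that
\[\gamma_\lambda=g^*-5\kappa\lambda\,g^**\gamma_\lambda,\qquad0\le\gamma_\lambda(x)\le C|x|^{-3}e^{-c\sqrt\lambda|x|}.\]
Since $g^*$ is not integrable, $\kappa\ne0$.

Put $\pi_\lambda=5\kappa\lambda\gamma_\lambda$. As $g^*\in L^1+L^2$, we may take Fourier transforms:
\[\hat\pi_\lambda=5\kappa\lambda(1-\hat\pi_\lambda)\,\hat g^*.\]
If $\hat\pi_\lambda(0)\ne1$, then $\hat g^*$ would be bounded near the origin, and the positive function $g^*$ would be integrable. So $\pi_\lambda$ is a probability density. Its second moment is $O(\lambda^{-1})$ and its fourth moment is $O(\lambda^{-2})$. By symmetry,
\[5\kappa\lambda(1-\hat\pi_\lambda(p))=c_\lambda|p|_2^2+O(|p|^4/\lambda),\]
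with $c_\lambda$ bounded. Letting $\lambda\to\infty$ gives $1=c|p|_2^2\,\hat g^*(p)$. So $g^*$ is a multiple of $g(0,\cdot)$, and by \eqref{e:bN} the multiple is $A$.

Now take the dilutions in the statement, and call $w_N(x)$ the left side there. These functions are bounded. By Proposition \ref{p:res}, (I2) and \eqref{e:kato}, they are asymptotically equicontinuous, and every limit solves
\[w=Agf-\kappa A\,g(w\alpha).\]
The difference $w'$ of two bounded solutions satisfies $\int w'^2d\alpha=-\kappa A\,g(w'\alpha,w'\alpha)\le0$, so it vanishes. Hence $w=Ag_{\kappa A\alpha}f$.
\end{proof}

\subsection{Hard obstacles}

\begin{prop}\label{p:hard}
Let $T_N\subset\Z^5$ be such that $T_N/N$ converges to a compact set $K$ for the Hausdorff distance, and let $f\in\DD(\R^5)$.
\begin{enumerate}[(i)]
\item We have $\liminf G_{\beta_c\setminus T_N}[f,f]\ge g_{\R^5\setminus K}(f,f)$.
\item Suppose in addition that $|T_N\cap\Lambda_t(x)|\le Ct^{13/4}N^{1/4}$ for all $x$ and $t\ge1$, and that $b_N\sum_{x\in T_N}\delta_{x/N}$ converges to a regular measure $\nu$ with support $K$. Then $G_{\beta_c\setminus T_N}[f,f]\to g_{\R^5\setminus K}(f,f)$.
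\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $A_N\to A$.

(i) By monotonicity we may assume that $\supp f$ is disjoint from $K$. Cover $K$ by finitely many open cubes of a small radius $\eta$, centred on $K$. Let $K'$ be the union of the concentric closed cubes of radius $5\eta$, and let $a=\lambda N^{-2}$ on $NK'$. By Lemma \ref{l:SL}(i),
\[G_a(v,y)\le CN^{-3}e^{-c\eta\sqrt\lambda}\]
when $v/N$ lies in a concentric cube of radius $4\eta$ and $y/N\in\supp f$. We remove the cubes of radius $\eta N$ one at a time by Lemma \ref{l:box}. This gives
\[G_{\beta_c\setminus T_N}[f,f]\ge G_a[f,f]-C_\eta e^{-c\eta\sqrt\lambda}.\]
By Proposition \ref{p:soft}, the limit of $G_a[f,f]$ is at least $g_{\R^5\setminus K'}(f,f)$. Let $\lambda\to\infty$, and then $\eta\to0$.

(ii) Let $a=\lambda N^3b_N$ on the edges $\{x,x+\mathbf e_1\}$ with $x\in T_N$. For large $N$ this is a dilution, and $G_{\beta_c\setminus T_N}\le G_a$. By Proposition \ref{p:soft}, $G_a[f,f]\to g_{\kappa A\lambda\nu}(f,f)$. Let $\lambda\to\infty$ and use \eqref{e:hard}.
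\end{proof}

\section{Thickness of the clusters}\label{s:thick}

To apply Proposition \ref{p:hard} to a cluster, we must show that it has a substantial mass around each of its points, at many scales.

Put $r_i=4^i$. Given $\theta\in(0,1)$, call the scale $i$ \emph{light} at $z\in\CC$ if $|\CC\cap\Lambda_{2r_i}(z)|<\theta r_i^{7/2}$. For a cluster of diameter larger than $16$, define $n=n(\CC)$ by $16r_n<\diam\CC\le64r_n$. Let $j(z)$ be the least $j\in[0,n]$ such that at least half of the scales in $(j,n]$ are light at $z$. Put
\[k(\CC)=n-\min_{z\in\CC}j(z).\]
Thus, for every $z\in\CC$ and every $j<n-k(\CC)$, fewer than half of the scales in $(j,n]$ are light at $z$.

\begin{prop}\label{p:thick}
There is $\theta>0$ such that, for all $n,k\ge0$ and $R\ge r_n$,
\[\E\,\#\{\CC:\ \CC\cap\Lambda_R\ne\emptyset,\ n(\CC)=n,\ k(\CC)\ge k\}\le C(R/r_n)^5\,2^{-k}.\]
\end{prop}

The idea is to throw random marks on the vertices. A light cluster has a fair chance of receiving no mark. On the other hand, the marked clusters form obstacles that strongly reduce the two-point function.

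\subsection{Screening in one annulus}

Let $r$ be a power of $4$. Fill $\Lambda_r\setminus\Lambda_{r/4}$, up to a boundary layer, with disjoint cubes $Q$ of side $s$. In each cube sample an independent critical FK-Ising configuration with free boundary conditions. Throw Poisson marks with intensity $s^{-7/2}$ per vertex. Let $\OO_Q$ be the union of the marked clusters in $Q$, and let $\OO=\bigcup_Q\OO_Q$.

\begin{lemma}\label{l:ann}
For every $\eps>0$ there are $\eta>0$ and $r_*$ with the following property. If $r\ge r_*$ and $s=\lfloor\eta r\rfloor$, then with probability at least $1-\eps$,
\[\max_{\Lambda_{r/4}}G_J(\cdot,y)\le\eps\max_{\Lambda_r}G_J(\cdot,y)\qquad\text{for all }J\le\beta_c\setminus\OO\text{ and }y\notin\Lambda_r.\]
\end{lemma}

\begin{proof}
\emph{One cube.} Let $h=s^{-7/2}$ and $\Sigma(B)^2=\sum_\CC|\CC\cap B|^2$, the sum being over the clusters in $Q$. Given the clusters, $|\OO_Q\cap B|$ is a sum of independent terms with total mean at most $h\Sigma(B)\Sigma(Q)$. Its fluctuation in $L^p$ is at most $C_p\Sigma(B)$. So Lemma \ref{l:mom} gives
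\[\big\||\OO_Q\cap\Lambda_t(x)|\big\|_p\le C_pt^{7/2}.\]
Proposition \ref{p:hard}(i), applied to the boundary of a cube, gives $\E[\Sigma(Q)^2]\ge cs^7$ for large $s$. Using $1-e^{-x}\ge x/(1+x)$ and the bound on the fourth moment of $\Sigma(Q)$, we get
\[\E|\OO_Q|\ge\E\Big[\frac{h\Sigma(Q)^2}{1+h\Sigma(Q)}\Big]\ge cs^{7/2}.\]
Call $Q$ good if $|\OO_Q|\ge c_0s^{7/2}$ and $|\OO_Q\cap\Lambda_t(x)|\le C_0t^{13/4}s^{1/4}$ for all $x$ and $t\ge1$. Use the Paley--Zygmund inequality for the first condition, and a union bound with $p=24$ for the second. For suitable $c_0,C_0$, the cube is good with a probability $p_s$ that is bounded away from zero.

\emph{Many cubes.} Let $s\to\infty$ and $s/r\to0$, along a subsequence on which $p_s\to p$ and $A_r\to A$. For each good cube and each $x\in\OO_Q$, put $a=\lambda r^{-2}s^5/|\OO_Q|$ on the edge $\{x,x+\mathbf e_1\}$. This is a dilution at scale $r$, with a constant $M$ that depends only on $\lambda$, and $G_{\beta_c\setminus\OO}\le G_a$.

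By the law of large numbers, the rescaled dilution converges in probability to $\alpha$, the measure with density $p\lambda$ on the unit annulus. For a fixed $f$, we have $g_{\kappa A\alpha}f\to0$ as $\lambda\to\infty$, uniformly on compact subsets of the open annulus. So Proposition \ref{p:soft} gives
\begin{equation}\label{e:screen}
\max_{0.3r\le|v|\le0.7r}\ r^{-2}\sum_{u\in\Lambda_r}G_{\beta_c\setminus\OO}(v,u)\to0\qquad\text{in probability.}
\end{equation}

\emph{Conclusion.} Let $w=G_J(\cdot,y)$. Fix a large integer $m$, and let $\ell=\lfloor r/(10m)\rfloor$. By \eqref{e:screen}, with probability tending to one, the factor in Lemma \ref{l:SL}(ii) is at most $3/4$ at all points with $0.3r\le|v|\le0.7r$. On this event,
\[w(v)\le(3/4)^m\max_{\Lambda_r}w\qquad\text{for }0.4r\le|v|\le0.6r.\]
Cover $\{|v|=r/2\}$ by a bounded number of boxes of radius $r/32$ centred on it. Removing them separates $\Lambda_{r/4}$ from $y$. So Lemma \ref{l:box} and (I2) give $\max_{\Lambda_{r/4}}w\le C(3/4)^m\max_{\Lambda_r}w$. Choose $m$ so that $C(3/4)^m\le\eps$.
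\end{proof}

\subsection{Counting clusters with many light scales}

\begin{lemma}\label{l:thin}
For every $\eps>0$ there is $\theta>0$ such that the following holds. Let $|x-y|>4r_n$ and $I,I'\subset\{1,\dots,n\}$. Let $\mathcal A$ be the event that $x$ and $y$ lie in the same cluster $\CC$, that $|\CC\cap\Lambda_{r_i}(x)|<\theta r_i^{7/2}$ for all $i\in I$, and that $|\CC\cap\Lambda_{r_i}(y)|<\theta r_i^{7/2}$ for all $i\in I'$. Then
\[\phi(\mathcal A)\le C|x-y|^{-3}\eps^{|I|+|I'|}.\]
\end{lemma}

\begin{proof}
Take $\eta$ and $r_*$ from Lemma \ref{l:ann} for $\eps'=\eps/(2e)$, with $\eta r_*\ge2$. Let $\theta<\min(r_*^{-7/2},(\eta/2)^{7/2})$. Then $\mathcal A$ is empty unless $r_i\ge r_*$ for all $i\in I\cup I'$.

Consider the disjoint annuli $\Lambda_{r_i}(x)\setminus\Lambda_{r_{i-1}}(x)$ for $i\in I$, and those around $y$ for $i\in I'$. Throw marks in each of them with intensity $\lfloor\eta r_i\rfloor^{-7/2}$. Let $T$ be the union of the marked clusters of the configuration on $\Z^5$. On $\mathcal A$, the cluster $\CC$ is unmarked with conditional probability at least $e^{-|I|-|I'|}$. By the Markov property,
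\[\phi(\mathcal A)\le e^{|I|+|I'|}\,\E\big[G_{\beta_c\setminus T}(x,y)\big].\]
By monotonicity, $T$ dominates the union of independent sets $\OO$, one for each annulus.

Now pass outwards from $x$ to $\Lambda_{r_n}(x)$, and then from $y$ to $\Lambda_{r_n}(y)$. We gain a factor $\eps'$ in each annulus where the conclusion of Lemma \ref{l:ann} holds. At the other scales we use that the maximum over a box increases with the box. Each of the chosen annuli thus contributes an independent factor of mean at most $2\eps'$. What remains at the end is at most $C|x-y|^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:thick}]
Take $\theta$ from Lemma \ref{l:thin} with $\eps=2^{-18}$. In a cluster that is being counted, choose $z$ with $j=j(z)\le n-k$. Choose $z'\in\CC$ with $|z-z'|>8r_n$, and let $j'=j(z')$.

The scale $j$ is not light at $z$. For $j\ge1$ this follows from the minimality of $j$, and for $j=0$ from $\theta<1$. The same holds for $j'$ at $z'$. So there are at least $\theta^2(r_jr_{j'})^{7/2}$ pairs
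\[x\in\CC\cap\Lambda_{2r_j}(z),\qquad y\in\CC\cap\Lambda_{2r_{j'}}(z').\]
For each such pair, $x\in\Lambda_{65R}$ and $4r_n<|x-y|\le64r_n$. For $i>j$ we have $\Lambda_{r_i}(x)\subset\Lambda_{2r_i}(z)$, and similarly for $y$. So the event of Lemma \ref{l:thin} occurs for some $I\subset(j,n]$ and $I'\subset(j',n]$ that contain at least half of these intervals.

Sum over $x,y,I,I'$ and divide by the number of pairs. The expected number of clusters with given $j,j'$ is at most
\[\frac{CR^5r_n^2\,(2\sqrt\eps)^{2n-j-j'}}{(r_jr_{j'})^{7/2}}=C(R/r_n)^5(256\sqrt\eps)^{2n-j-j'}=C(R/r_n)^5\,2^{-(2n-j-j')}.\]
It remains to sum over $j\le n-k$ and $j'\le n$.
\end{proof}

\begin{cor}\label{c:arm}
For $1\le r\le R$, we have $\phi(0\lr\Z^5\setminus\Lambda_R)\le CR^{-3/2}$ and $\phi(\Lambda_r\lr\Z^5\setminus\Lambda_R)\le C(r/R)^{1/2}$.
\end{cor}

\begin{proof}
Let $\CC_0$ be the cluster of the origin. By translation invariance, the Cauchy--Schwarz inequality, Proposition \ref{p:thick} with $k=0$, and (I2),
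\[|\Lambda_{r_n}|\,\phi(n(\CC_0)=n)=\E\sum_{n(\CC)=n}|\CC\cap\Lambda_{r_n}|\le C\Big(\E\sum_\CC|\CC\cap\Lambda_{r_n}|^2\Big)^{1/2}\le Cr_n^{7/2}.\]
Since clusters are finite, summing over $n$ gives the first bound.

Next let $m<n$, and suppose that a cluster with $n(\CC)=n$ contains a point $z\in\Lambda_{r_m}$. The case $k(\CC)\ge n-m$ has probability at most $C2^{m-n}$. Otherwise, some scale $i$ with $m<i\le\lceil(m+n)/2\rceil$ is not light at $z$. Then $\Lambda_{3r_i}$ contains at least $\theta r_i^{7/2}$ points of clusters with $n(\CC)=n$. By Markov's inequality and the first bound, this has probability at most $C(r_i/r_n)^{3/2}$. The sum over $i$ is at most $C2^{m-n}$. Summing over $n$ gives the second bound.
\end{proof}

\section{The scaling limit}\label{s:limit}

Let $\XX$ be the space of pairs $(K,\nu)$, where $K\subset\R^5$ is a compact set of positive diameter and $\nu$ is a finite measure on $K$. We use the Hausdorff distance and weak convergence. Let $\XX_\delta$ consist of the pairs for which $K$ has diameter at least $\delta$ and meets $\overline B(0,1/\delta)$. We consider point processes on $\XX$ with finitely many points in each $\XX_\delta$. Their topology is generated by the sums of bounded continuous functions supported in some $\XX_\delta$. Convergence thus means that the macroscopic clusters converge one by one.

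Let $\Gamma_N$ be the collection of the pairs $(\CC/N,\nu_\CC)$, over the clusters of $\phi$ with more than one vertex.

\begin{thm}\label{t:main}
As $N\to\infty$, $\Gamma_N$ converges in law to a point process $\Gamma$ with the following properties.
\begin{enumerate}
\item Almost surely, every $(K,\nu)\in\Gamma$ has $\nu$ regular and $K=\supp\nu$. Moreover, $\E\sum_\Gamma\nu(f_0)\nu(f)=g(f_0,f)$ for $f_0,f\in\DD(\R^5)$.
\item The factorial moment measures $\MM_m$ of $\Gamma$ determine its law, and
\[\MM_{m+1}(d\nu_1,\dots,d\nu_m,d\nu)=\MM_m(d\nu_1,\dots,d\nu_m)\,\NN_V(d\nu),\]
where $\NN_V$ is the excursion measure of $V=\R^5\setminus\bigcup_i\supp\nu_i$.
\item For every M\"obius transformation $\tau$, with conformal factor $|\tau'|$, the law of $\Gamma$ is invariant under $(K,\nu)\mapsto(\tau(K),\tau_*(|\tau'|^{7/2}\nu))$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:balls}
For disjoint closed balls $B_1,B_2$, the probability $\phi(NB_1\lr NB_2)$ converges to a positive limit. The limit is the same for any two pairs of balls that are related by a M\"obius transformation.
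\end{cor}

\begin{proof}
Fix a centre. There are only countably many radii for which, with positive probability, some set of $\Gamma$ meets the closed ball but not its interior. By dilation invariance there are none. So the event that one set meets both balls is almost surely a continuity event. Its probability is positive by (1) and invariant by (3).
\end{proof}

We now prove Theorem \ref{t:main}.

\subsection{Subsequential limits}

\begin{lemma}\label{l:tight}
The processes $\Gamma_N$ are tight. The number of points in each $\XX_\delta$ has an exponential moment that is bounded for large $N$. In every subsequential limit, almost surely each $(K,\nu)$ has $\nu$ regular and $K=\supp\nu$.
\end{lemma}

\begin{proof}
By Corollary \ref{c:arm}, there is $\eta$ such that $\Lambda_{\eta N}$ is connected to the complement of $\Lambda_{\delta N/10}$ with probability at most $1/2$. Explore the clusters of the vertices of $\Lambda_{\eta N}$ one at a time. By (I1), at least $m$ of them make this connection with probability at most $2^{-m}$. Covering $\overline B(0,N/\delta)$ by finitely many such boxes gives the exponential moment. Corollary \ref{c:arm} also shows that the diameters in $\XX_\delta$ are tight, and Lemma \ref{l:mom} does the same for the masses.

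By Proposition \ref{p:thick}, the indices $k(\CC)$ of the clusters in $\XX_\delta$ are tight. So are the constants $F$ in \eqref{e:upper}. By Skorokhod's theorem, along a subsequence we may assume that the clusters, their indices and these constants all converge almost surely. Let $(K,\nu)$ be one of the limits. Every $z\in K$ is a limit of rescaled points of the corresponding clusters, and a lower bound on the mass of a closed box passes to the limit. So the hypotheses of Lemma \ref{l:crit} hold, with sets $I_z$ of lower density at least $1/2$.
\end{proof}

Let $\Gamma$ be a subsequential limit, with factorial moment measures $\MM_m$, where $\MM_0$ is a unit mass. We identify a pair $(K,\nu)$ with $\nu$. Disintegrate $\MM_{m+1}=\MM_m(d\vec\nu)\,\NN^{\vec\nu}(d\nu)$, and put $V(\vec\nu)=\R^5\setminus\bigcup_i\supp\nu_i$.

\begin{prop}\label{p:axioms}
For every $m\ge0$ and $\MM_m$-a.e.\ $\vec\nu$, the measure $\NN^{\vec\nu}$ is an excursion measure of $V(\vec\nu)$.
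\end{prop}

\begin{proof}
\emph{A discrete identity.} Let $f_0,f\in\DD(\R^5)$ have disjoint supports. For a finite set $T$, let $\E_T$ be the expectation for the model with couplings $\beta_c\setminus T$ on the vertices outside $T$. Put
\[\sigma(f)=b_N\sum_{x\notin T}\sigma_xf(x/N),\qquad Z_T=\E_T[e^{\sigma(f)}].\]
Let $\CC_x$ be the cluster of $x\notin T$. Conditioning on it and on $\sigma_x=1$ gives
\[\E_T\big[e^{-\nu_{\CC_x}(f)}Z_{T\cup\CC_x}\big]=\E_T\big[(1+\sigma_x)e^{-\sigma(f)}\big]=Z_T-\E_T\big[\sigma_xe^{\sigma(f)}\big].\]
Summing against $b_Nf_0(x/N)$, we obtain
\begin{equation}\label{e:id}
\E_T\sum_\CC\nu_\CC(f_0)\Big(1-e^{-\nu_\CC(f)}\frac{Z_{T\cup\CC}}{Z_T}\Big)=\frac{\E_T[\sigma(f_0)e^{\sigma(f)}]}{Z_T}.
\end{equation}
The summands are non-negative, and the right side is bounded uniformly in $T$ and $N$.

\emph{Small clusters.} By monotonicity and Corollary \ref{c:arm}, for all $s>0$,
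\begin{equation}\label{e:tail}
\E_T\sum_\CC\nu_\CC(f_0)\mathbf 1_{\{\diam\CC>sN\}}\le Cs^{-3/2}.
\end{equation}
The sum over all clusters is at most $CN^{3/2}$.

Let $\CC$ meet $N\supp f_0$ and have diameter at most $tN$, with $t\ge2/N$ small. Then $\nu_\CC(f)=0$. Couple the FK configurations outside $T\cup\CC$ and outside $T$ monotonically. Let $D\ge0$ be the difference between the two values of $\sum_{\CC'}\nu_{\CC'}(f)^2$. By Lemma \ref{l:box}, $\E[D]\le Ct^3$.

We have $Z_T=\E_T\prod_{\CC'}\cosh\nu_{\CC'}(f)\ge1$. Both $\log\cosh x$ and $x^2/2-\log\cosh x$ are superadditive on $[0,\infty)$. Hence
\[Z_T-Z_{T\cup\CC}\le\E\Big[\min(1,D)\prod_{\CC'}\cosh\nu_{\CC'}(f)\Big]\le Ct^{2.7}.\]
The last step uses H\"older's inequality, the bound $\cosh^px\le\cosh px$, and (I6). Now sum over dyadic $t$ using \eqref{e:tail}. The clusters of diameter at most $sN$ contribute at most $Cs^{1.2}$ to \eqref{e:id}, uniformly in $T$ and in large $N$.

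\emph{Large clusters.} Work in the coupling from the proof of Lemma \ref{l:tight}. Let $T$ be a union of $m$ clusters that converge to $\vec\nu$, and write $V=V(\vec\nu)$. The error in (I6) is $O(1/N)$, and the spins of $T$ contribute $O(N^{-2})$ to $G_{\beta_c\setminus T}[f,f]$. So Proposition \ref{p:hard}(ii), or Proposition \ref{p:soft} if $m=0$, gives
\[Z_T\to e^{g_V(f,f)/2}.\]
This holds for every non-negative combination of $f_0$ and $f$. So $(\sigma(f_0),\sigma(f))$ converges to a Gaussian vector, with bounded exponential moments. The right side of \eqref{e:id} therefore converges to $g_V(f_0,f)$. If a further cluster $\CC$ converges to $\nu$, the same argument gives $Z_{T\cup\CC}/Z_T\to e^{-q_\nu(f)/2}$, where $q_\nu$ is taken relative to $V$.

\emph{Passing to the limit.} Let $H\ge0$ be bounded, continuous and supported in some $\XX_\delta^m$. Apply \eqref{e:id} to the union of $m$ distinct clusters, multiply by $H$, sum over the $m$-tuples and take expectations. By the Markov property, the left side becomes a sum over $(m+1)$-tuples of distinct clusters. Lemmas \ref{l:mom} and \ref{l:tight} give uniform integrability. Let $N\to\infty$, and then remove the cut-off on small clusters. As $H$ is arbitrary, we get for $\MM_m$-a.e.\ $\vec\nu$
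\begin{equation}\label{e:lim}
\NN^{\vec\nu}\big[\nu(f_0)\big(1-e^{-\nu(f)-q_\nu(f)/2}\big)\big]=g_V(f_0,f).
\end{equation}
This holds for a countable family of pairs $(f_0,f)$ simultaneously, and then for all pairs by monotone convergence. It contains condition (3) of Definition \ref{d:exc}. Condition (2) follows in the same way from \eqref{e:tail}, and regularity comes from Lemma \ref{l:tight}.

Finally, $f_0$ need not be supported in $V$ in \eqref{e:lim}. So, away from $\supp f$, the measure $\NN^{\vec\nu}[\nu(dx)(1-e^{-\nu(f)})]$ is at most $g_Vf(x)\,dx$, and it does not charge $\R^5\setminus V$. Since $f$ is arbitrary and $\supp\nu$ is not a single point, $\nu(\R^5\setminus V)=0$ for $\NN^{\vec\nu}$-a.e.\ $\nu$.
\end{proof}

\subsection{Uniqueness and conformal invariance}

\begin{proof}[Proof of Theorem \ref{t:main}]
Consider two subsequential limits, and suppose that they have the same $\MM_m$. By Proposition \ref{p:axioms} and Theorem \ref{t:unique}, their kernels $\NN^{\vec\nu}$ agree $\MM_m$-a.e. So they have the same $\MM_{m+1}$. By induction all factorial moment measures agree. These determine the law, because of the exponential moments in Lemma \ref{l:tight}. This proves the convergence and (2). Statement (1) follows from Lemma \ref{l:tight} and \eqref{e:two}.

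Let $\tau$ be a M\"obius transformation, with pole $x_0$ if it has one. By Corollary \ref{c:arm}, almost surely no set of $\Gamma$ contains $x_0$. So the image of $\Gamma$ is well defined. For open sets $V$ that do not contain $x_0$,
\[g_{\tau(V)}(\tau(x),\tau(y))=|\tau'(x)|^{-3/2}|\tau'(y)|^{-3/2}g_V(x,y).\]
Hence the substitution $f\mapsto|\tau'|^{7/2}f\circ\tau$ turns the quadratic form $g_{\tau(V)}$ into $g_V$. So condition (3) of Definition \ref{d:exc} is preserved by the map in the theorem. Conditions (1) and (2) are preserved because $\tau$ is a diffeomorphism away from $x_0$. Moreover, an excursion measure of $V$ is also one of $V$ with a point removed, since points are polar and regular measures have no atoms.

The image of $\Gamma$ therefore satisfies Proposition \ref{p:axioms} with $V(\vec\nu)\setminus\{\tau(\infty)\}$ in place of $V(\vec\nu)$, and so does $\Gamma$. The same induction shows that the two have the same law.
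\end{proof}

\begin{rem}
Theorems \ref{t:unique} and \ref{t:main}(2) describe $\Gamma$ entirely through the measures carried by the sign clusters of the metric graph GFF. We expect the sets of $\Gamma$ to have the law of the five-dimensional limit of \cite{CD2}. A proof would need the analogue of Section \ref{s:thick} for that model, which we have not carried out. We also do not claim that the bounded sequence $A_N$ in \eqref{e:bN} converges. It affects only the normalization of the measures.
\end{rem}

\end{document}
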